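\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks, citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\epsilon{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hd}{\widehat{d}}
\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PU}{PU}

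\title[The Singer conjecture over every field for complex surfaces]{The Singer conjecture over every field for compact complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the mod $p$ Singer conjecture, in the limit over all finite covers, for aspherical compact complex surfaces with residually finite fundamental group.
The convergence is uniform over all fields and all local systems.
To do so, we determine the K\"ahler and quasi-projective groups whose profinite completion has positive rank gradient.
The main step is to show that every finitely presented group with this property is large.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed manifold is \emph{aspherical} if its universal cover is contractible.
The Singer conjecture predicts that the $L^2$-Betti numbers of such a manifold vanish outside the middle degree.
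When the fundamental group is residually finite, L\"uck's approximation theorem (\cite{Luc1}) expresses these numbers as limits of rational Betti numbers of finite covers, divided by the degree.
L\"uck also asked whether such limits depend on the coefficient field (see \cite{Luc2}).
This leads to the following statement, known for $k=\F_p$ as the $\F_p$-Singer conjecture.
As in \cite{AOS2}, we take the limit over the directed set of all connected finite covers.

\begin{conj}[Singer conjecture over a field]\label{conj}
Let $X$ be a closed aspherical manifold with residually finite fundamental group and let $k$ be a field.
If $2i \neq \dim_{\mathbb{R}} X$, then
\[
  \lim_{Y \to X} \frac{b_i(Y,k)}{\deg(Y/X)}=0.
\]
\end{conj}

For $k=\Q$, Hodge theory is an effective tool on K\"ahler manifolds.
Gromov (\cite{Gro}, see also \cite{ABR}) used it to show that a K\"ahler group with non-zero first $L^2$-Betti number is commensurable with a surface group, up to finite kernel.
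Albanese, Di Cerbo and Lombardi (\cite{ADL}) proved the Singer conjecture for all aspherical compact complex surfaces with residually finite fundamental group.

For $k=\F_p$, these analytic methods do not apply, and the conclusion can fail.
Indeed, Avramidi, Okun and Schreve (\cite{AOS1}) constructed counterexamples of real dimension seven for every odd prime $p$.
In real dimension four, the conjecture is open.
Our main result settles it for complex surfaces.

\begin{thmA}[Corollary \ref{singer}]\label{A}
Let $X$ be an aspherical compact complex surface with residually finite fundamental group, and let $\epsilon>0$.
Then there is a connected finite cover $X_0 \to X$ with the following property.
For every connected finite cover $Y \to X_0$, every field $k$ and every local system $V$ of finite-dimensional $k$-vector spaces on $Y$, we have
\begin{enumerate}[label=\textup{(\roman*)}]
\item $h^i(Y,V) \le \epsilon n \rk V$ for all $i \neq 2$, and
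\item $|h^2(Y,V)-\chi(X) n \rk V| \le \epsilon n \rk V$,
\end{enumerate}
where $n=\deg(Y/X)$ and $\chi(X)$ is the topological Euler characteristic.
In particular, Conjecture \ref{conj} holds for compact complex surfaces.
\end{thmA}

\begin{rem}
We make two comments on the scope of Theorem \ref{A}.
\begin{enumerate}
\item Theorem \ref{surfaces} characterizes all compact complex surfaces, aspherical or not, for which its conclusion holds.
\item It gives convergence along every tower of finite covers, Galois or not, which eventually dominates each finite cover of $X$.
We do not prove convergence along an arbitrary residual tower.
\end{enumerate}
\end{rem}

By Poincar\'e duality, Theorem \ref{A} is a statement about $H^1$.
We bound $H^1$ for all coefficients at once by counting generators of finite quotients.
For a finitely generated group $\Gamma$, let $\hd(\Gamma)$ be the least number of topological generators of its profinite completion $\widehat{\Gamma}$.
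The \emph{profinite rank gradient} of $\Gamma$ is
\[
  \rho(\Gamma) := \inf_{\Lambda} \frac{\hd(\Lambda)-1}{[\Gamma:\Lambda]},
\]
where $\Lambda$ ranges over the subgroups of finite index.
For example, if $C$ is a hyperbolic algebraic curve, then $\rho(\pi_1(C))=-\chi(C)>0$.
We say that $\Gamma$ is \emph{of curve type} if a subgroup of finite index has a surjection onto such a group $\pi_1(C)$ which induces an isomorphism of profinite completions.
The next result is the analogue of Gromov's theorem for $\rho$, and it holds in every dimension.

\begin{thmA}[Theorem \ref{dichotomy}]\label{B}
Let $X$ be a compact K\"ahler manifold, a smooth complex quasi-projective variety or a compact complex surface.
Suppose that $\Gamma=\pi_1(X)$ has infinite profinite completion.
Then $\rho(\Gamma)=0$ unless $\Gamma$ is of curve type.
In either case, we have
\[
  \lim_{Y \to X} \frac{b_1(Y,k)}{\deg(Y/X)}=\rho(\Gamma),
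\]
uniformly over all fields $k$.
\end{thmA}

For instance, $\rho(\Gamma)=0$ for every lattice $\Gamma$ in $\PU(m,1)$ with $m \ge 2$, whether or not it is arithmetic or cocompact (Corollary \ref{lattices}).
For lattices of higher rank, stronger results on sublinear growth of the number of generators are due to Fr\k{a}czyk, Mellick and Wilkens (\cite{FMW}), but these do not cover groups of rank one.

To prove Theorem \ref{B}, we have to produce a fibration over a curve from a lower bound on numbers of generators.
Recall that a group is \emph{large} if a subgroup of finite index surjects onto the free group $F_2$ of rank two.
By results of Beauville, Siu, Catanese and Arapura, a large K\"ahler or quasi-projective group gives such a fibration on a finite cover.
The main point is therefore the following purely group-theoretic statement.

\begin{thmA}[Theorem \ref{large}]\label{C}
Every finitely presented group $\Gamma$ with $\rho(\Gamma)>0$ is large.
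\end{thmA}

Finite presentation is necessary, by Osin's examples of torsion groups (\cite{Osi}).
The closest earlier results are due to Lackenby.
In \cite{Lac1}, he showed that positive rank gradient and failure of property $(\tau)$ lead to a virtual splitting.
In \cite{Lac2}, he proved largeness under the assumption that mod $p$ homology grows linearly along the derived $p$-series.
Combined with the fibration theorem, the latter result already gives the lower limit in Conjecture \ref{conj} for K\"ahler surfaces.
Theorem \ref{C} has a weaker hypothesis, and this is what controls the upper limit and makes the bounds uniform in the coefficients.

We borrow from \cite{Lac1} and \cite{Lac2} the plan of finding small cuts in finite covers of a presentation complex, by alternating between passing to a cover and averaging.
Since homology is not available under our hypothesis, the cuts are constructed differently.
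We divide the vertices of a cover into $N$ classes of comparable size.
If $N$ is large, then the edges inside one class are too few to generate a suitable finite quotient.
On the corresponding cover, each class therefore breaks into a huge number of blocks with no edges between them.
Regrouping the blocks at random into $N$ classes lowers the proportion of cut edges by a fixed factor (Proposition \ref{small cuts}).
Once this proportion is small, the fundamental group surjects onto an amalgam of finite groups which is large.

\section{Preliminaries}

\subsection{Notation and conventions}

We use the following conventions.
\begin{enumerate}
\item Manifolds and varieties are connected, and covers are unramified.
A \emph{curve} is a smooth complex algebraic curve, not necessarily projective.
A curve $C$ is \emph{hyperbolic} if $\chi(C)<0$.

\item For a finitely generated group $\Gamma$, we denote by $d(\Gamma)$ the least number of generators.
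The number $\hd(\Gamma)$ is the maximum of $d(Q)$ over all finite quotients $Q$ of $\Gamma$.

\item Let $\varphi$ be a real-valued function on the set of finite index subgroups of $\Gamma$.
We write $\lim_{\Lambda} \varphi(\Lambda)=a$ if for every $\epsilon>0$, there is a finite index subgroup $\Lambda_0$ such that $|\varphi(\Lambda)-a|<\epsilon$ for all finite index subgroups $\Lambda \subseteq \Lambda_0$.
Limits over the connected finite covers of a space $X$ are defined by taking $\Gamma=\pi_1(X)$.

\item Local systems have finite rank.
For a local system $V$ of $k$-vector spaces on $Y$, we write $h^i(Y,V):=\dim_k H^i(Y,V)$ and $b_i(Y,k):=h^i(Y,k)$.
\end{enumerate}

\subsection{Profinite rank gradient}

Let $\Gamma$ be a finitely generated group.
For finite index subgroups $\Lambda' \subseteq \Lambda$, we have
\[
  \hd(\Lambda')-1 \le [\Lambda:\Lambda'](\hd(\Lambda)-1).
\]
This is Schreier's inequality, applied to a dense subgroup of $\widehat{\Lambda}$ with $\hd(\Lambda)$ generators.
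Hence the infimum defining $\rho(\Gamma)$ is a limit, and
\begin{equation}\label{multiplicative}
  \rho(\Lambda)=[\Gamma:\Lambda]\rho(\Gamma).
\end{equation}
If $\widehat{\Gamma}$ is finite, then $\rho(\Gamma)<0$.
If $\widehat{\Gamma}$ is infinite, then
\begin{equation}\label{limit}
  \rho(\Gamma)=\lim_{\Lambda} \frac{\hd(\Lambda)}{[\Gamma:\Lambda]} \ge 0.
\end{equation}

The next two lemmas are standard.
We give proofs in the form that we need.

\begin{lem}[\textup{cf.~\cite{AJN}}]\label{normal subgroup}
Let $\Gamma$ be a finitely generated group and let $M$ be a finitely generated normal subgroup.
Suppose that $M$ has infinite image in $\widehat{\Gamma}$ and that $\Gamma/M$ has infinite profinite completion.
Then $\rho(\Gamma)=0$.
\end{lem}

\begin{proof}
For a finite index subgroup $\Lambda$, put $a:=[M:M\cap\Lambda]$ and $b:=[\Gamma:\Lambda M]$, so that $[\Gamma:\Lambda]=ab$.
Schreier's inequality gives
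\[
  \frac{\hd(\Lambda)}{ab} \le \frac{d(M \cap \Lambda)+d(\Lambda M/M)}{ab} \le \frac{d(M)}{b}+\frac{d(\Gamma/M)}{a}.
\]
By assumption, each of $a$ and $b$ can be made arbitrarily large.
Neither decreases when $\Lambda$ is replaced by a subgroup, so both can be made large at the same time.
\end{proof}

\begin{lem}\label{cocycles}
Let $\Lambda$ be a finitely presented group and let $V$ be a finite-dimensional representation of $\Lambda$ over a field $k$.
Then
\[
  \dim_k H^1(\Lambda,V) \le \hd(\Lambda) \dim_k V.
\]
\end{lem}

\begin{proof}
We prove this bound for the space $Z^1(\Lambda,V)$ of cocycles.

Suppose first that $k$ is finite.
A basis $z_1,\dots,z_s$ of $Z^1(\Lambda,V)$ defines a homomorphism
\[
  \theta:\Lambda \longrightarrow V^{\oplus s} \rtimes \GL(V), \qquad \gamma \longmapsto (z_1(\gamma),\dots,z_s(\gamma);\gamma|_V),
\]
whose image is finite.
Choose $\hd(\Lambda)$ elements $\gamma_i \in \Lambda$ whose images generate $\theta(\Lambda)$.
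A cocycle $z$ which vanishes at every $\gamma_i$ vanishes on the subgroup that they generate.
Since $z(\gamma)$ depends only on $\theta(\gamma)$, we get $z=0$.
This proves the bound.

For general $k$, fix a basis of $V$ and a finite presentation of $\Lambda$.
The representation is defined over a finitely generated subring $R \subseteq k$, and $Z^1(\Lambda,V)$ is the kernel of the matrix of Fox derivatives of the relators, which has entries in $R$.
Reduce the representation modulo a maximal ideal of $R$.
The residue field is finite and the rank of this matrix does not increase, so the first case applies.
\end{proof}

\subsection{Fibrations over curves}

We recall three facts from complex geometry.
Let $X$ be a compact K\"ahler manifold, a smooth complex quasi-projective variety or a compact complex surface.
By a \emph{fibration}, we mean a surjective holomorphic map $f:X \to C$ onto a curve with connected general fiber.
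In the quasi-projective case, we require $f$ to be algebraic.

\begin{thm}[\textup{\cite{Siu}, \cite{Cat1} and its appendix, \cite[Section V]{Ara}}]\label{fibration theorem}
Let $X$ be a compact K\"ahler manifold or a smooth complex quasi-projective variety.
If $\pi_1(X)$ surjects onto $F_2$, then $X$ has a fibration over a hyperbolic curve.
\end{thm}

Given a fibration $f:X \to C$, we attach to each point of $C$ the greatest common divisor of the multiplicities of the components of its fiber.
This makes $C$ an orbifold with finitely many cone points, whose fundamental group we denote by $\pi_1^{\orb}(f)$.
This group surjects onto $\pi_1(C)$.
If it is infinite, then it has a finite index subgroup isomorphic to the fundamental group of a curve $C'$ with $\chi(C') \le 0$.

\begin{lem}[\textup{\cite[Lemma 1.5]{Nor}, \cite{CKO}, \cite{Cat2}}]\label{exact sequence}
Let $f:X \to C$ be a fibration with general fiber $F$.
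Then there is an exact sequence
\[
  \pi_1(F) \longrightarrow \pi_1(X) \longrightarrow \pi_1^{\orb}(f) \longrightarrow 1.
\]
\end{lem}

This is a topological statement.
Outside the K\"ahler and quasi-projective cases, we use it only for elliptic surfaces, for which we also refer to \cite[Chapter II]{FM}.
The last fact is a consequence of the Enriques--Kodaira classification.

\begin{thm}[\textup{\cite[Theorems IV.3.1 and VI.1.1]{BHPV}}]\label{classification}
Let $X$ be a compact complex surface with $b_1(X,\Q) \ge 2$.
Then $X$ is K\"ahler or has a fibration whose general fiber has genus one.
\end{thm}

\section{Groups of positive profinite rank gradient}\label{sec3}

This section contains the proof of Theorem \ref{C}.
We fix the following data throughout.

\begin{setting}\label{setting}
Let $\Gamma$ be a finitely presented group with $\rho:=\rho(\Gamma)>0$.
Fix a presentation with $r$ generators whose relators have total length $\ell$, and let $K$ be its presentation complex.
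We also fix an integer $N \ge 8r/\rho$.
\end{setting}

Let $Y \to K$ be a connected cover of finite degree $n$.
Then $Y$ has $n$ vertices.
Its edges are oriented, and exactly $r$ of them start at each vertex.
By the definition of $\rho$, there is a finite quotient $Q$ of $\pi_1(Y)$ such that
\begin{equation}\label{many generators}
  d(Q)>\rho n.
\end{equation}

Choose a spanning tree of $Y$.
The group $\pi_1(Y)$ is generated by the edges of $Y$, with one relation $e=1$ for each edge $e$ of the tree and one relation for each $2$-cell.
We write $g_e \in Q$ for the image of an edge $e$, and call it the \emph{label} of $e$.
The labels generate $Q$.
The connected Galois cover $Y_Q \to Y$ with group $Q$ has vertices $(v,x)$, where $v$ is a vertex of $Y$ and $x \in Q$.
An edge $e$ from $v$ to $w$ lifts to an edge from $(v,x)$ to $(w,xg_e)$ for each $x \in Q$.

\subsection{Colorings with small cuts}

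\begin{defn}
Let $Y \to K$ be a connected cover of finite degree $n$.
A \emph{coloring} of $Y$ is a map from its vertex set to $\{1,\dots,N\}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A coloring is \emph{balanced} if each color is taken by at most $2n/N$ vertices.
\item An edge is a \emph{$j$-edge} if both of its endpoints have color $j$.
It is \emph{cut} if its endpoints have different colors.
\item The \emph{cut ratio} of a coloring is the number of cut edges divided by $n$.
\end{enumerate}
\end{defn}

For a balanced coloring and every $j$, the choice of $N$ gives
\begin{equation}\label{few edges}
  \#\{j\text{-edges}\} \le \frac{2rn}{N} \le \frac{\rho n}{4}.
\end{equation}

\begin{lem}\label{improvement}
Let $Y \to K$ be a connected cover of finite degree $n$, where
\begin{equation}\label{large degree}
  2^{3\rho n/4}>4N^2.
\end{equation}
Suppose that $Y$ has a balanced coloring with cut ratio $s$.
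Then some connected finite cover of $Y$ has a balanced coloring with cut ratio at most $(1-\frac{1}{2N})s$.
\end{lem}

\begin{proof}
We may assume that $s>0$.
Choose a finite quotient $Q$ of $\pi_1(Y)$ satisfying \eqref{many generators}.
We will color the cover $Y_Q$, which has degree $n':=n|Q|$ over $K$.

\textbf{Step.1}:
We divide the vertices of $Y_Q$ into small blocks.

Let $A_j$ be the set of vertices of $Y$ of color $j$, and let $H_j \subseteq Q$ be the subgroup generated by the labels of the $j$-edges.
By \eqref{few edges}, we have $d(H_j) \le \rho n/4$.
Adjoining a new element to a subgroup of $Q$ at least doubles its order, so
\[
  d(Q) \le d(H_j)+\log_2 [Q:H_j].
\]
It follows that $[Q:H_j] \ge 2^{3\rho n/4}$.

A \emph{block} is a non-empty set of the form $A_j \times xH_j$ with $1 \le j \le N$ and $x \in Q$.
The blocks partition the vertex set of $Y_Q$.
By \eqref{large degree}, every block $P=A_j \times xH_j$ satisfies
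\begin{equation}\label{small blocks}
  \frac{|P|}{n'}=\frac{|A_j|}{n[Q:H_j]} \le \eta:=\frac{2}{N}\,2^{-3\rho n/4}<\frac{1}{2N^3}.
\end{equation}
If $e$ is a $j$-edge, then $g_e \in H_j$, so each lift of $e$ has both endpoints in the same block.
If $e$ is cut, then each lift of $e$ joins two distinct blocks.
Thus exactly $sn'$ edges of $Y_Q$ join distinct blocks.

\textbf{Step.2}:
We color the blocks at random.

Give each block a color in $\{1,\dots,N\}$, uniformly and independently, and give each vertex the color of its block.
Let $s'$ be the cut ratio of this coloring.
An edge inside a block is never cut, and an edge joining distinct blocks is cut with probability $1-1/N$.
Hence the expectation of $s'$ is $(1-1/N)s$, and Markov's inequality gives
\begin{equation}\label{markov}
  \Pr\Bigl(s'>\Bigl(1-\frac{1}{2N}\Bigr)s\Bigr) \le \frac{2N-2}{2N-1}<1-\frac{1}{2N}.
\end{equation}

Let $S_i$ be the number of vertices of $Y_Q$ which receive color $i$.
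Its expectation is $n'/N$.
By independence and \eqref{small blocks}, its variance is at most
\[
  \frac{1}{N}\sum_P |P|^2 \le \frac{\eta (n')^2}{N}.
\]
Chebyshev's inequality then shows that $\Pr(S_i>2n'/N) \le \eta N$.
The probability that the coloring is not balanced is therefore at most $\eta N^2<1/(2N)$.
Together with \eqref{markov}, this shows that some outcome is balanced and has $s' \le (1-\frac{1}{2N})s$.
\end{proof}

\begin{prop}\label{small cuts}
For every $\beta>0$, some connected finite cover of $K$ has a balanced coloring with cut ratio at most $\beta$.
\end{prop}

\begin{proof}
Since $\rho>0$, the group $\widehat{\Gamma}$ is infinite.
Hence $K$ has a connected cover whose degree $n$ is finite, at least $N$, and satisfies \eqref{large degree}.
This cover has a balanced coloring, because $\lceil n/N \rceil \le 2n/N$.
The inequality \eqref{large degree} remains true on further finite covers, so we can apply Lemma \ref{improvement} as many times as we wish.
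\end{proof}

\subsection{Amalgams of finite groups}

We now turn a small cut into a large quotient.
This step is a variant of the splitting argument in \cite{Lac1}, carried out in a finite quotient.

\begin{thm}[Theorem \ref{C}]\label{large}
Every finitely presented group $\Gamma$ with $\rho(\Gamma)>0$ is large.
\end{thm}

\begin{proof}
We use the notation of Setting \ref{setting}.
By Proposition \ref{small cuts}, there is a connected cover $Y \to K$ of finite degree $n$ with a balanced coloring of cut ratio at most $\rho/(4(1+\ell^2))$.
Choose a finite quotient $Q$ of $\pi_1(Y)$ satisfying \eqref{many generators}, with labels $g_e$.

\textbf{Step.1}:
We define the amalgam.

Let $B$ be the set consisting of the cut edges, together with all edges of each $2$-cell whose boundary contains a cut edge.
An edge lies on at most $\ell$ cells of dimension two, and each such cell has at most $\ell$ edges.
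Hence
\begin{equation}\label{small B}
  |B| \le \frac{\rho n}{4}.
\end{equation}
Let $G_0 \subseteq Q$ be generated by the labels of the edges in $B$.
For $1 \le j \le N$, let $G_j \subseteq Q$ be generated by $G_0$ and the labels of the $j$-edges.
Every edge is either cut or a $j$-edge for some $j$, so $G_1,\dots,G_N$ generate $Q$.

There are at least three indices $j$ with $G_j \neq G_0$.
Otherwise, \eqref{few edges} and \eqref{small B} would give $d(Q) \le 3\rho n/4$, contrary to \eqref{many generators}.
Let $\Theta$ be the free product of $G_1,\dots,G_N$ amalgamated over their common subgroup $G_0$.

\textbf{Step.2}:
We construct a surjection $\psi:\pi_1(Y) \to \Theta$.

For $e \in B$, let $\psi(e)$ be the element $g_e$ of $G_0 \subseteq \Theta$.
For a $j$-edge $e$, let $\psi(e)$ be the element $g_e$ of $G_j \subseteq \Theta$.
When both rules apply, they agree.
The edges of the spanning tree are sent to $1$.

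Consider a $2$-cell of $Y$.
If its boundary contains a cut edge, then all its edges are sent to $G_0$.
If not, then all its vertices have the same color $j$, and all its edges are sent to $G_j$.
In both cases, the boundary word is evaluated in a single subgroup of $Q$, where it is trivial.
Thus $\psi$ is a well-defined homomorphism.
Its image contains generators of every $G_j$, so it is surjective.

\textbf{Step.3}:
We show that $\Theta$ is large.

The inclusions $G_j \subseteq Q$ induce a surjection $\Theta \to Q$, whose kernel $\Phi$ meets every conjugate of every $G_j$ trivially.
Regard $\Theta$ as the fundamental group of a star-shaped graph of groups, with $G_0$ on the central vertex and on the $N$ edges.
Then $\Phi$ acts freely on the Bass--Serre tree, and so it is the fundamental group of the quotient graph (\cite[Chapter I]{Ser}).
This graph has $\sum_{j=0}^N [Q:G_j]$ vertices and $N[Q:G_0]$ edges.
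By Step.1, its Euler characteristic is
\[
  [Q:G_0]\Bigl(1-\sum_{j=1}^N \Bigl(1-\frac{1}{[G_j:G_0]}\Bigr)\Bigr) \le [Q:G_0]\Bigl(1-\frac{3}{2}\Bigr)<0.
\]
Therefore $\Phi$ is free of rank at least two.
The subgroup $\psi^{-1}(\Phi)$ has finite index in $\Gamma$ and surjects onto $F_2$.
\end{proof}

\section{Fundamental groups of complex manifolds}\label{sec4}

In this section, we deduce Theorem \ref{B} from Theorem \ref{large}.
We first record what happens in the exceptional case.

\begin{lem}\label{curve case}
Let $\Gamma$ be a finitely generated group, $\Lambda \subseteq \Gamma$ be a finite index subgroup and $C$ be a curve with $\chi(C) \le 0$.
Suppose that there is a surjection $\Lambda \to \pi_1(C)$ which induces an isomorphism of profinite completions.
Then
\[
  \rho(\Gamma)=\frac{-\chi(C)}{[\Gamma:\Lambda]}=\lim_{\Lambda'} \frac{\dim_k H^1(\Lambda',k)}{[\Gamma:\Lambda']},
\]
uniformly over all fields $k$.
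\end{lem}

\begin{proof}
A subgroup $\Lambda' \subseteq \Lambda$ of finite index $t$ is the preimage of $\pi_1(C')$ for a connected cover $C' \to C$ of degree $t$, and these two groups have isomorphic profinite completions.
The abelianization of a finitely generated group is determined by its profinite completion.
Hence
\[
  \hd(\Lambda')=\dim_k H^1(\Lambda',k)=b_1(C',\Q)=-t\chi(C)+c,
\]
where $c=2$ if $C$ is projective and $c=1$ otherwise.
Since $t$ is unbounded, the lemma follows.
\end{proof}

\begin{thm}[Theorem \ref{B}]\label{dichotomy}
Let $X$ be a compact K\"ahler manifold, a smooth complex quasi-projective variety or a compact complex surface.
Suppose that $\Gamma=\pi_1(X)$ has infinite profinite completion.
Then the following assertions hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item We have $\rho(\Gamma)>0$ if $\Gamma$ is of curve type, and $\rho(\Gamma)=0$ otherwise.
\item Uniformly over all fields $k$, we have
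\[
  \lim_{Y \to X} \frac{b_1(Y,k)}{\deg(Y/X)}=\rho(\Gamma).
\]
\end{enumerate}
\end{thm}

\begin{proof}
The group $\Gamma$ is finitely presented, since $X$ has the homotopy type of a finite complex.
If $\Gamma$ is of curve type, then both assertions follow from Lemma \ref{curve case}.
If $\rho(\Gamma)=0$, then (2) follows from \eqref{limit} and Lemma \ref{cocycles}.
It remains to assume that $\rho(\Gamma)>0$ and to prove that $\Gamma$ is of curve type.

\textbf{Step.1}:
We find a fibration on a finite cover.

A finite cover of $X$ belongs to the same one of the three classes of manifolds.
By \eqref{multiplicative} and Theorem \ref{large}, we may therefore assume that there is a surjection $\Gamma \to F_2$.
We claim that $X$ has a fibration $f:X \to C$ such that $\pi_1^{\orb}(f)$ has infinite profinite completion.

If $X$ is compact K\"ahler or quasi-projective, then this follows from Theorem \ref{fibration theorem}.
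Otherwise, $X$ is a non-K\"ahler surface with $b_1(X,\Q) \ge 2$.
By Theorem \ref{classification}, it has a fibration $f$ with general fiber of genus one.
By Lemma \ref{exact sequence}, the kernel of $\Gamma \to \pi_1^{\orb}(f)$ is abelian.
Since $F_2$ has no non-trivial abelian normal subgroup, $\pi_1^{\orb}(f)$ surjects onto $F_2$.
This proves the claim.

\textbf{Step.2}:
We remove the contribution of the fiber.

Let $M$ be the kernel of $\Gamma \to \pi_1^{\orb}(f)$.
It is finitely generated by Lemma \ref{exact sequence}.
As $\rho(\Gamma)>0$, Lemma \ref{normal subgroup} shows that the image of $M$ in $\widehat{\Gamma}$ is finite.
Choose an open subgroup of $\widehat{\Gamma}$ which meets this image trivially, and let $\Lambda$ be its preimage in $\Gamma$.
After shrinking $\Lambda$, we may assume that its image in $\pi_1^{\orb}(f)$ is isomorphic to $\pi_1(C')$ for a curve $C'$ with $\chi(C') \le 0$.

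The kernel $M \cap \Lambda$ of the surjection $\Lambda \to \pi_1(C')$ has trivial image in $\widehat{\Lambda} \subseteq \widehat{\Gamma}$.
Hence this surjection induces an isomorphism of profinite completions.
Finally, Lemma \ref{curve case} gives $\chi(C')=-[\Gamma:\Lambda]\rho(\Gamma)<0$.
Thus $\Gamma$ is of curve type.
\end{proof}

\begin{rem}\label{residually finite}
Suppose that $\Gamma$ is residually finite and of curve type.
Then the surjection $\Lambda \to \pi_1(C)$ in the definition is an isomorphism.
In particular, $\Gamma$ has a finite index subgroup of cohomological dimension at most two.
\end{rem}

\begin{cor}\label{lattices}
Let $\Gamma$ be a lattice in $\PU(m,1)$ with $m \ge 2$.
Then $\rho(\Gamma)=0$.
\end{cor}

\begin{proof}
The group $\Gamma$ is infinite, finitely generated and linear, hence residually finite.
By Selberg's lemma and \eqref{multiplicative}, we may assume that it is torsion-free.
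The quotient of the complex ball by $\Gamma$ is then a smooth quasi-projective variety (see \cite{Mok} for the non-compact case).
Every finite index subgroup of $\Gamma$ has cohomological dimension $2m$ or $2m-1$.
The assertion follows from Remark \ref{residually finite} and Theorem \ref{dichotomy}.
\end{proof}

\section{Cohomology growth of complex surfaces}\label{sec5}

We finish by determining the compact complex surfaces whose cohomology is asymptotically concentrated in the middle degree.
Theorem \ref{A} is a special case.

\begin{thm}\label{surfaces}
Let $X$ be a compact complex surface and put $\Gamma:=\pi_1(X)$.
The following conditions are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $\widehat{\Gamma}$ is infinite and $\Gamma$ is not of curve type.
\item For every $\epsilon>0$, there is a connected finite cover $X_0 \to X$ such that
\[
  \sum_{i \neq 2} h^i(Y,V) \le \epsilon \deg(Y/X) \rk V
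\]
for every connected finite cover $Y \to X_0$ and every local system $V$ on $Y$ over any field.
\item For some field $k$ and all $i \neq 2$, we have
\[
  \lim_{Y \to X} \frac{b_i(Y,k)}{\deg(Y/X)}=0.
\]
\end{enumerate}
\end{thm}

\begin{proof}
(a) $\Rightarrow$ (b):
Let $V$ be a local system on a connected finite cover $Y$ of $X$, and put $\Lambda:=\pi_1(Y)$.
We have $h^0(Y,V) \le \rk V$.
Since $H^1(Y,V)=H^1(\Lambda,V)$, Lemma \ref{cocycles} gives $h^1(Y,V) \le \hd(\Lambda)\rk V$.
The same bounds hold for the dual local system $V^{\vee}$.
As $Y$ is a closed oriented $4$-manifold, Poincar\'e duality gives $h^{4-i}(Y,V)=h^i(Y,V^{\vee})$.
Therefore
\[
  \sum_{i \neq 2} h^i(Y,V) \le 2(\hd(\Lambda)+1)\rk V.
\]
By Theorem \ref{dichotomy}, we have $\rho(\Gamma)=0$.
Since $\widehat{\Gamma}$ is infinite, \eqref{limit} shows that $(\hd(\Lambda)+1)/[\Gamma:\Lambda]$ tends to zero.
This proves (b).

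(b) $\Rightarrow$ (c):
Take $V$ to be the constant local system $k$.

(c) $\Rightarrow$ (a):
The case $i=0$ shows that $X$ has connected finite covers of unbounded degree, so $\widehat{\Gamma}$ is infinite.
The case $i=1$ and Theorem \ref{dichotomy} show that $\Gamma$ is not of curve type.
\end{proof}

\begin{cor}[Theorem \ref{A}]\label{singer}
Let $X$ be an aspherical compact complex surface with residually finite fundamental group, and let $\epsilon>0$.
Then there is a connected finite cover $X_0 \to X$ such that
\[
  \sum_{i \neq 2} h^i(Y,V) \le \epsilon n \rk V
  \quad \text{and} \quad
  |h^2(Y,V)-\chi(X) n \rk V| \le \epsilon n \rk V
\]
for every connected finite cover $Y \to X_0$ and every local system $V$ on $Y$ over any field, where $n=\deg(Y/X)$.
\end{cor}

\begin{proof}
Every finite index subgroup of $\Gamma=\pi_1(X)$ is the fundamental group of a closed aspherical $4$-manifold, and so has cohomological dimension four.
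In particular, $\Gamma$ is infinite, and so is $\widehat{\Gamma}$ by residual finiteness.
By Remark \ref{residually finite}, $\Gamma$ is not of curve type.
Theorem \ref{surfaces} now gives the first inequality.
The second follows from the first and the identity
\[
  \sum_{i=0}^4 (-1)^i h^i(Y,V)=\chi(X) n \rk V. \qedhere
\]
\end{proof}

\begin{rem}
Let $X$ be an aspherical compact K\"ahler manifold of complex dimension $m \ge 3$ with residually finite fundamental group.
The same argument proves Conjecture \ref{conj} for $X$ in degrees $0$, $1$, $2m-1$ and $2m$.
It gives no information in the other degrees.
\end{rem}

\begin{thebibliography}{BHPV}

\bibitem[ABR]{ABR} D.~Arapura, P.~Bressler and M.~Ramachandran, \emph{On the fundamental group of a compact K\"ahler manifold}, Duke Math. J. \textbf{68} (1992), 477--488.

\bibitem[ADL]{ADL} M.~Albanese, L.~F.~Di Cerbo and L.~Lombardi, \emph{Aspherical complex surfaces, the Singer conjecture, and Gromov--L\"uck inequality $\chi \ge |\sigma|$}, preprint (2023).

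\bibitem[AJN]{AJN} M.~Ab\'ert, A.~Jaikin-Zapirain and N.~Nikolov, \emph{The rank gradient from a combinatorial viewpoint}, Groups Geom. Dyn. \textbf{5} (2011), 213--230.

\bibitem[AOS1]{AOS1} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. \textbf{226} (2021), 711--723.

\bibitem[AOS2]{AOS2} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Homology growth, hyperbolization, and fibering}, Geom. Funct. Anal. \textbf{34} (2024), 303--376.

\bibitem[Ara]{Ara} D.~Arapura, \emph{Geometry of cohomology support loci for local systems. I}, J. Algebraic Geom. \textbf{6} (1997), 563--597.

\bibitem[BHPV]{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, second edition, Springer, 2004.

\bibitem[Cat1]{Cat1} F.~Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, with an appendix by A.~Beauville, Invent. Math. \textbf{104} (1991), 263--289.

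\bibitem[Cat2]{Cat2} F.~Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom. (2003), special issue, S13--S27.

\bibitem[CKO]{CKO} F.~Catanese, J.~Keum and K.~Oguiso, \emph{Some remarks on the universal cover of an open K3 surface}, Math. Ann. \textbf{325} (2003), 279--286.

\bibitem[FM]{FM} R.~Friedman and J.~W.~Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem[FMW]{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, preprint (2023).

\bibitem[Gro]{Gro} M.~Gromov, \emph{Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{308} (1989), 67--70.

\bibitem[Lac1]{Lac1} M.~Lackenby, \emph{Expanders, rank and graphs of groups}, Israel J. Math. \textbf{146} (2005), 357--370.

\bibitem[Lac2]{Lac2} M.~Lackenby, \emph{Detecting large groups}, J. Algebra \textbf{324} (2010), 2636--2657.

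\bibitem[L\"uc1]{Luc1} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem[L\"uc2]{Luc2} W.~L\"uck, \emph{Approximating $L^2$-invariants by their classical counterparts}, EMS Surv. Math. Sci. \textbf{3} (2016), 269--344.

\bibitem[Mok]{Mok} N.~Mok, \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, in: Perspectives in analysis, geometry, and topology, Progr. Math. \textbf{296}, Birkh\"auser, 2012, 331--354.

\bibitem[Nor]{Nor} M.~V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

\bibitem[Osi]{Osi} D.~Osin, \emph{Rank gradient and torsion groups}, Bull. Lond. Math. Soc. \textbf{43} (2011), 10--16.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem[Siu]{Siu} Y.-T.~Siu, \emph{Strong rigidity for K\"ahler manifolds and the construction of bounded holomorphic functions}, in: Discrete groups in geometry and analysis, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 124--151.

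\end{thebibliography}

\end{document}
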